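# Minimax Volumes of Integral and Mod $p$ Cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guth estimated the volume that a family of mod 2 cycles in a ball must reach in order to detect a tower of Steenrod squares. He also posed the problem for integral cycles. There his cancellation argument is unavailable, and a large gap remained between the upper and lower bounds.

We determine, up to a constant factor, the minimax volume of every Steenrod operation applied to the fundamental class, for integral and mod $p$ cycles, in all dimensions and at all primes. All other mod $p$ classes are determined up to a power of a logarithm. We also show that complex algebraic cycles can be polynomially less efficient than general integral cycles.

## 1 Introduction

In this work we estimate the volume needed to support a given cohomology class of the space of integral or mod $p$ cycles in a cube.

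Throughout, fix a prime $p$ and integers $1\le k<n$, and write $c=n-k$. Let $G$ be $\mathbb Z$ or $\mathbb Z_p=\mathbb Z/p$. When $G=\mathbb Z$ we assume $c\ge2$, since otherwise the space of cycles is weakly equivalent to a circle. Homology and cohomology have $\mathbb Z_p$ coefficients unless stated otherwise. Constants, including those implied by $\lesssim$ and $\asymp$, depend only on $n$ and $p$.

Let $\mathcal Z$ be the space of relative $k$-cycles with coefficients in $G$ in $I^n=[0,1]^n$, with the flat topology. (The cube and the ball are bilipschitz equivalent.) By the Almgren Isomorphism Theorem [Al, GL], $\mathcal Z$ is weakly equivalent to $K(G,c)$. Let $a\in H^c(\mathcal Z)$ be the mod $p$ fundamental class. A *family* is a continuous map $F:X\to\mathcal Z$ from a finite complex. The *minimax volume* of a nonzero homogeneous class $\xi$ is
$$\mathbb V(\xi)=\inf_{F^*\xi\neq0}\ \sup_{y\in X}\mathbf M(F(y)),$$
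where $\mathbf M$ denotes mass.

### 1.1 Steenrod towers and the main theorems

We index Steenrod operations from below. On a class of degree $d$, let $P_i=\mathrm{Sq}_i=\mathrm{Sq}^{d-i}$ if $p=2$. If $p$ is odd and $i\equiv d\pmod 2$, let $P_i=P^{(d-i)/2}$. Thus $P_0u=u^p$. A *tower* is a class
$$x=\beta^{\varepsilon_1}P_{i_1}\cdots\beta^{\varepsilon_m}P_{i_m}\beta^{\varepsilon_{m+1}}a,\qquad 0\le i_1\le\dots\le i_m\le c-1,\quad \varepsilon_l\in\{0,1\},$$
where $\beta$ is the Bockstein, subject to the following rules.

- If $p=2$, every $\varepsilon_l$ is $0$.
- If $p$ is odd, every $P_{i_l}$ must be defined, and $\varepsilon_1=0$ when $i_1=0$.
- If $G=\mathbb Z$, then $\varepsilon_{m+1}=0$ and $i_m\le c-2$.

These are the usual admissible monomials. A tower with no index equal to $0$ is a *generator*, so every tower is a power of a generator. By the theorems of Serre and Cartan [Se, Ca], $H^*(\mathcal Z)$ is the free graded-commutative algebra on the generators (polynomial if $p=2$). The towers form a basis of the submodule generated by $a$ over the Steenrod algebra.

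Define the *weights* of a tower and of a monomial in the generators by
$$w(x)=\prod_{l=1}^m p^{\frac{c-i_l}{n-i_l}},\qquad w(x_1\cdots x_r)=\big(w(x_1)^{n/c}+\dots+w(x_r)^{n/c}\big)^{c/n}.$$
The two definitions agree on towers. The weight $w(\xi)$ of a class is the least weight of a monomial that occurs in it.

**Theorem 1.1.** *Let $\phi$ be a homogeneous element of the mod $p$ Steenrod algebra with $\phi(a)\ne0$. Then $\mathbb V(\phi(a))\asymp w(\phi(a))$. In particular, every tower satisfies*
$$\mathbb V(x)\asymp\prod_{l=1}^m p^{\frac{n-k-i_l}{n-i_l}}.$$

For example, for integral 1-cycles in $I^4$ and $q\ge1$, we obtain
$$\mathbb V(\mathrm{Sq}_0^r\mathrm{Sq}_1^qa)\asymp2^{3r/4+2q/3},\qquad \mathbb V(P_0^r\beta P_1^qa)\asymp p^{3r/4+2q/3}\quad(p\text{ odd}).$$

**Theorem 1.2.** *Let $\xi\neq0$ be homogeneous of positive degree. Choose a monomial of least weight in $\xi$, and let $s$ be the number of distinct generators in it. Then*
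$$w(\xi)\lesssim\mathbb V(\xi)\lesssim s^{k/n}\,w(\xi),\qquad s\lesssim(1+\log w(\xi))^{c-1}.$$

Theorem 1.1 is the case $s=1$. When $s$ is unbounded, we do not remove the logarithmic gap.

Guth asked whether real algebraic cycles detect every mod 2 class in degree comparable to its minimax volume [Gu]. For integral cycles the natural competitors are complex. Suppose that $G=\mathbb Z$ and that $n,k$ are even. Let $\mathbb D(\xi)$ be the least $d$ such that $\xi$ is detected by a family whose members are restrictions to $I^n\subset\mathbb C^{n/2}$ of complex algebraic cycles $\sum g_bZ_b$ with $\sum|g_b|\deg Z_b\le d$. This number is finite, because sums of parallel complex planes detect every class (see Section 2.3). The complex version of Guth's question has a negative answer.

**Theorem 1.3.** *Suppose in addition that $c\ge4$. Let $x_q=\mathrm{Sq}_1^qa$ if $p=2$, and $x_q=P_1^q\beta P_2a$ if $p$ is odd. Then*
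$$\mathbb V(x_q)\asymp p^{q(c-1)/(n-1)},\qquad\text{whereas}\qquad \mathbb D(x_q)\gtrsim p^{qc/n}.$$

For curves in $\mathbb C^3$, the two exponents are $3q/5$ and $2q/3$.

### 1.2 Main technical challenges

Guth obtains upper bounds by bending many parallel planes onto a common skeleton, where they cancel mod 2. Over $\mathbb Z$ the multiplicities add up instead. We deal with this by building a real $(k+1)$-cycle, rounding it continuously to an integral chain, and taking the boundary. The mass of the result is controlled by the cubes that carry it, regardless of multiplicities. The real cycle comes from one fixed homomorphism from 0-cycles, defined by slicing along dyadic space-filling orders.

For the lower bounds we cut the cube once for each operation in the tower. A constant lost at each cut would change the exponent. We avoid this by tracking the total surface area of the pieces, to which most cuts contribute only an additive error.

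### 1.3 Earlier estimates of minimax volumes

Gromov treated cup powers of mod 2 cycles [Gr]. For $G=\mathbb Z_2$, Guth proved the upper bound for towers in Theorem 1.1, and the lower bound with $2-\epsilon$ in place of $2$ [Gu, Theorem 2].

Appendix 2 of [Gu] considers integral cycles. The lower bounds carry over. Complex algebraic cycles give nearly matching upper bounds for some classes, subject to an unchecked continuity statement, and a large gap is recorded for many others. Theorem 1.1 closes that gap for towers, removes the $\epsilon$, and covers odd primes. Further upper bounds for cup powers appear in [AHK]. The Weyl laws of [LMN, GL, Wu] concern cup powers with mod 2 coefficients.

Our Lemma 3.1 is the mod $p$ form of Guth's Vanishing Lemma, and combining it with iterated convex cuts is his strategy, following [Gr]. Convex equipartitions parametrized by configuration spaces come from [KHA, BZ], and iterated ones appear in [BS].

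### 1.4 Organization of Content

Section 2 fixes definitions. Section 3 relates Steenrod powers to cutting the cube, and Section 4 proves the lower bounds. Section 5 turns 0-cycles into $k$-cycles of small mass. Section 6 proves Theorems 1.1 and 1.2, and Section 7 proves Theorem 1.3. Appendix A contains the estimate for rounding.

## 2 Definitions

### 2.1 Relative cycles and the class of a family

Chains are flat chains of finite mass in $I^n$, modulo chains in $\partial I^n$. For a cycle $T$, let $\mathcal F(T)$ be the infimal mass of a filling. Cycles of dimension less than $n$ satisfy $\mathcal F(T)\lesssim\mathbf M(T)$, and every $n$-cycle is a multiple of $[I^n]$ [FF, Fl].

We recall Almgren's description of the class $[F]\in H^c(X;G)$ of a family; see also [Gu, Section 1]. On a fine cell structure of $X$, choose chains $\Gamma(\sigma)$ of dimension $k+\dim\sigma$ such that

- $\partial\Gamma(\sigma)=\Gamma(\partial\sigma)$;
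- $\Gamma(v)=F(v)$ at vertices;
- $\Gamma(\sigma)$ has small mass when $\dim\sigma>0$.

For $\dim\sigma<c$, inductively choose $D(\sigma)$ with $\partial D(\sigma)=\Gamma(\sigma)-D(\partial\sigma)$. For $\dim\sigma=c$, write $\Gamma(\sigma)-D(\partial\sigma)=\zeta(\sigma)[I^n]$. Then $[F]$ is the class of the cocycle $\zeta$. It is homotopy invariant and additive in $F$, and it reduces mod $p$ to $F^*a$.

Subcubes of $I^n$ are parallel to the axes, and $\ell(Q)$ is the side length of $Q$. Let $T_Q\in\mathcal Z$ be the restriction of $T$ to the interior of $Q$, rescaled to unit size. This is locally Lipschitz in $T$, and continuous in $Q$ by the homotopy formula.

**Lemma 2.1.** *There is $\eta>0$ with the following property. If $Q(y)$ is a continuous family of subcubes and $\mathcal F(F(y)_{Q(y)})<\eta$ for all $y$, then $[F]=0$.*

*Proof.* Enlarging $Q(y)$ linearly to $I^n$ gives a homotopy, so we may assume $Q(y)=I^n$. Triangulate $X$ so finely that $\mathbf M(\Gamma(\sigma))<\eta$ for $0<\dim\sigma\le c$. Choose $D(v)$ of mass less than $\eta$, and choose the other $D(\sigma)$ by the isoperimetric inequality. Then $\zeta(\sigma)[I^n]$ has mass $\lesssim\eta$. For small $\eta$ this forces $\zeta=0$. ∎

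### 2.2 Level numbers

The *level numbers* of a tower are
$$N_j(x)=p^{\#\{l\,:\,i_l<j\}},\qquad1\le j\le c.$$
Put $\theta_0=0$ and $\theta_j=k/(n-j+1)$ for $1\le j\le c+1$. The numbers $e_j=\theta_{j+1}-\theta_j$, for $0\le j\le c$, are positive and sum to $1$. Moreover $\sum_{j>i}e_j=(c-i)/(n-i)$. From this identity and induction on $m$, respectively,
$$w(x)=\prod_{j=1}^cN_j(x)^{e_j},\qquad \deg x=\sum_{j=1}^cN_j(x)+\sum_{l=1}^{m+1}\varepsilon_lp^{\,l-1}.\tag{1}$$
In particular, a tower is determined by its level numbers and its degree.

### 2.3 The space of 0-cycles

Let $\mathcal B$ be the group of finite $G$-linear combinations of points of $I^c$, with points of $\partial I^c$ set to zero. By the Dold–Thom theorem it is a $K(G,c)$. Its fundamental class $\iota$ is determined by its restriction to the sphere $I^c/\partial I^c$. We identify $H^*(\mathcal B)$ with $H^*(\mathcal Z)$ by matching fundamental classes. The map $z\mapsto z\times I^k$ from $\mathcal B$ to $\mathcal Z$ has class $\pm\iota$.

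The *type* of $z\in\mathcal B$ is $(n_1,\dots,n_c)$, where $n_j$ is the number of points in the projection of $\operatorname{spt}z$ to the first $j$ coordinates. These projections, ordered lexicographically, form a planar tree whose leaves are labelled by elements of $G$.

The labelled trees index the cells of a CW structure on $\mathcal B$. Its cellular chain algebra is the $c$-fold reduced bar construction of $\mathbb Z_p[G]$, with the shuffle product [Mi]. On the closure of a cell, no $n_j$ exceeds its value in the interior.

## 3 Cutting Schemes

### 3.1 Cyclic powers

Let the cyclic group $C_p$ act on the space $\mathrm{Conf}_p(U)$ of $p$ distinct ordered points in a vector space $U$ of dimension $i+1$. The generator $\omega_{(p-1)i}$ of $H^{(p-1)i}(BC_p)$ pulls back nontrivially to $\mathrm{Conf}_p(U)/C_p$. This is trivial for $i=0$, and otherwise follows from [BLZ, Theorem 6.1]; see also [CL]. Fix a finite invariant complex $E=E(U)\subset\mathrm{Conf}_p(U)$ such that the pullback to $E/C_p$ is nonzero.

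**Lemma 3.1.** *Let $Y$ be a finite complex and let $u\in H^d(Y)$, with $P_iu$ defined. Suppose that $u$ pulls back to zero on a subcomplex $A\subset Y\times E$ whose $C_p$-translates cover $Y\times E$. Then $P_iu=0$.*

*Proof.* Let $L=K(\mathbb Z_p,d)$. Steenrod's construction [SE, Chapter VII], [Ha, Section 4.L] provides a class in $H^{pd}(EC_p\times_{C_p}L^{\wedge p})$ with two properties. It vanishes on the basepoint section. Its restriction to the diagonal $BC_p\times L$ is $\sum_t\omega_t\times D_t(\iota_d)$, where $D_{(p-1)i}$ is a nonzero multiple of $P_i$.

Represent the pullback of $u$ by a map $f:Y\times E\to L$ that sends $A$ to the basepoint. Let $g$ generate $C_p$. The equivariant map
$$(y,e)\mapsto f(y,e)\wedge f(y,ge)\wedge\dots\wedge f(y,g^{p-1}e),$$
together with an equivariant map $E\to EC_p$, induces a map $Y\times E/C_p\to EC_p\times_{C_p}L^{\wedge p}$.

Since the translates of $A$ cover, the image lies in the basepoint section. Thus Steenrod's class pulls back to zero. On the other hand, $f$ is homotopic to a map independent of $e$, so the pullback equals $\sum_t\omega_t\times D_t(u)$. The Künneth formula gives $D_{(p-1)i}(u)=0$. ∎

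### 3.2 Iterated equipartitions

Let $K\subset I^n$ be a convex body, let $U\subset\mathbb R^n$, and let $(v_1,\dots,v_p)\in E(U)$. By [AHA] there are constants $b_r$, unique up to a common shift, such that the convex sets
$$K_r=\{y\in K:\ \langle y,v_r\rangle+b_r\ge\langle y,v_{r'}\rangle+b_{r'}\text{ for all }r'\}$$
have equal volumes. The differences $b_r-b_{r'}$ are locally bounded, so uniqueness implies that the pieces depend continuously on $K$ and the $v_r$. They are permuted by $C_p$, and the walls between them have normals in $U$.

The *inner cube* of $K$ is the cube centered at its centroid with side
$$\frac{\operatorname{vol}K}{n(n+1)\operatorname{area}\partial K}.$$
It lies in the interior of $K$. Indeed, every width of $K$ is at least $\operatorname{vol}K/\operatorname{area}\partial K$, and the distance from the centroid to a supporting hyperplane is at least $1/(n+1)$ of the corresponding width.

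**Definition 3.2.** A *cutting scheme* consists of subspaces $U_1,\dots,U_r$ and operations $\kappa_0,\dots,\kappa_r$ on convex bodies. Each $\kappa_l$ is either the identity or passage to the inner cube, possibly shrunk about its center by a fixed factor. We require that $\kappa_r$ is of the second kind.

A *run* from $K$ begins with the single piece $\kappa_0(K)$. In round $l$, each piece is cut into $p$ parts using its own point of $E(U_l)$, and $\kappa_l$ is applied to each part. The run ends with $p^r$ disjoint *terminal cubes*. Put
$$\Lambda(T,K)=\max_{\text{runs from }K}\ \min_{\text{terminal }Q}\ \mathcal F(T_Q).$$

Runs form a compact space, so $\Lambda$ is continuous.

**Proposition 3.3.** *Let $x=\beta^{\varepsilon_1}P_{i_1}\cdots\beta^{\varepsilon_r}P_{i_r}\phi(a)$, where $\phi$ is a Steenrod operation. Consider a cutting scheme with $\dim U_l=i_l+1$. If $F$ is a family on $Y$, the bodies $K(y)$ vary continuously, and $\Lambda(F(y),K(y))<\eta$ for all $y$, then $F^*x=0$.*

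*Proof.* For $r=0$ this follows from Lemma 2.1. For $r\ge1$, let $\Lambda'$ belong to the scheme with $U_1$ and $\kappa_0$ deleted. Write $K_b(y,e)$, $1\le b\le p$, for the parts of $\kappa_0(K(y))$ determined by $e\in E=E(U_1)$. Then
$$\Lambda(F(y),K(y))=\max_e\min_b\Lambda'(F(y),K_b(y,e)).$$
Hence the open sets $O_b=\{\Lambda'(F(y),K_b(y,e))<\eta\}$ cover $Y\times E$, and $C_p$ permutes them transitively.

Take an invariant triangulation so fine that each simplex lies in some $O_b$. Let $A$ be the union of the simplices in $O_1$. By induction, $\beta^{\varepsilon_2}P_{i_2}\cdots\phi(F^*a)$ pulls back to zero on $A$. Now apply Lemma 3.1. ∎

## 4 Lower Bounds

### 4.1 The area of an iterated equipartition

**Lemma 4.1.** *For $0\le i\le n-2$ there is a sequence $U_1,U_2,\dots$ of $(i+1)$-dimensional subspaces with the following property. Start from $I^n$, and in round $l$ cut every piece as above using a point of $E(U_l)$. After $q$ rounds, the pieces have total surface area $\lesssim p^{q/(n-i)}$.*

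*Proof.* Identify $\mathbb R^n$ with the polynomials of degree less than $n$. For $s\in\mathbb R$, let $U(s)$ be the orthogonal complement of the polynomials vanishing to order at least $i+1$ at $s$.

Let $P$ be a subspace of dimension $i+1$, with orthogonal projection $\pi_P$. Then $\pi_P$ fails to be injective on $U(s)$ exactly when the Wronskian of a basis of $P$ vanishes at $s$. This happens for at most $n^2$ values of $s$. Put $b=n(n^2+1)$. By compactness of the Grassmannian there is $\delta>0$ such that, for every $P$, all but at most $n^2$ of $s=1,\dots,b$ satisfy
$$|\pi_Pu|\ge\delta|u|\qquad\text{for all }u\in U(s).\tag{2}$$
We use $U(1),\dots,U(b)$, repeated periodically.

Consider one period, starting from a piece $K$ of volume $v$. Let $\alpha_1\ge\dots\ge\alpha_n$ be the semiaxes of its John ellipsoid, and let $P$ be spanned by the first $i+1$ axes. Since $K\subset I^n$, we have $v\lesssim\alpha_{i+1}^{\,n-i}$.

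Suppose a round satisfies (2) for this $P$. For every unit vector $u\in U(s)$, the width of $K$ in direction $u$ is at least $2\delta\alpha_{i+1}\gtrsim v^{1/(n-i)}$. A hyperplane section of $K$ has area at most $nv$ divided by the width in the normal direction. So each wall created inside $K$ in this round has area $\lesssim v^{1-1/(n-i)}$. The number of such walls is bounded in terms of $n$ and $p$.

Any other round multiplies the total surface area by at most $p$, because surface area is monotone on convex bodies. At the end of the period, the descendants of $K$ therefore have total surface area at most
$$p^{n^2}\big(\operatorname{area}\partial K+Cv^{1-1/(n-i)}\big).$$

Let $A_j$ be the total surface area after $j$ periods. Summing over the $p^{jb}$ pieces of volume $p^{-jb}$ gives
$$A_{j+1}\le p^{n^2}\big(A_j+Cp^{jb/(n-i)}\big).$$
Since $p^{b/(n-i)}\ge p^{n^2+1}$, it follows that $A_j\lesssim p^{jb/(n-i)}$. An incomplete period costs a factor of at most $p^b$. ∎

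### 4.2 Towers and their products

**Proposition 4.2.** *For each tower $x$ and subcube $Q_0$ there is a continuous function $\Lambda:\mathcal Z\to\mathbb R$ such that:*

1. *$F^*x=0$ whenever $\Lambda\circ F<\eta$ everywhere.*
2. *If $\Lambda(T)\ge\eta$, the mass of $T$ in the interior of $Q_0$ is $\gtrsim w(x)\ell(Q_0)^k$.*

*Proof.* Divide $i_1,\dots,i_m$ into at most $c$ blocks of equal indices. In each block use the subspaces of Lemma 4.1. Pass to inner cubes at the beginning and at the end of each block, and nowhere else. Let $\Lambda=\Lambda(\cdot,Q_0)$. Then (1) is Proposition 3.3.

A block of $q$ indices equal to $i$ cuts a cube of side $\ell$ into $N=p^q$ pieces of volume $\ell^n/N$. Their total surface area is $A\lesssim\ell^{n-1}N^{1/(n-i)}$. By convexity of $t\mapsto t^{-k}$, their inner cubes satisfy
$$\sum\ell(Q)^k\gtrsim N\left(\frac{\ell^n/N}{A/N}\right)^k\gtrsim\ell^kN^{(c-i)/(n-i)}.$$
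There are at most $c$ blocks, so the terminal cubes of every run satisfy $\sum\ell(Q)^k\gtrsim w(x)\ell(Q_0)^k$.

If $\Lambda(T)\ge\eta$, then in some run every terminal cube has $\mathcal F(T_Q)\ge\eta$. By the isoperimetric inequality, each of these disjoint cubes contains mass $\gtrsim\ell(Q)^k$. This proves (2). ∎

**Corollary 4.3.** *Every nonzero homogeneous class $\xi$ of positive degree satisfies $\mathbb V(\xi)\gtrsim w(\xi)$.*

*Proof.* If $F$ detects $\xi$, then it detects a monomial $x_1\cdots x_r$ occurring in $\xi$. Put $w_b=w(x_b)$ and $\nu=\sum_b w_b^{n/c}$. Choose dyadic cubes $Q_b$ with disjoint interiors and with sides between $\frac12(w_b^{n/c}/\nu)^{1/n}$ and $(w_b^{n/c}/\nu)^{1/n}$. They fit in $I^n$, largest first, because their total volume is at most $1$. Let $\Lambda_b$ be the function associated with $x_b$ and $Q_b$.

Suppose the open sets $\{\Lambda_b\circ F<\eta\}$ covered $X$. Then $X$ would be a union of subcomplexes $X_b$ of a subdivision, with $F^*x_b$ vanishing on $X_b$. The product would vanish, a contradiction. Hence some $y$ satisfies $\Lambda_b(F(y))\ge\eta$ for every $b$, and
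$$\mathbf M(F(y))\gtrsim\sum_bw_b^{1+k/c}\nu^{-k/n}=\nu^{c/n}\ge w(\xi).\qquad∎$$

We also need a vanishing result for 0-cycles that loses no constant.

**Lemma 4.4.** *Let $x$ be a tower and $1\le j\le c$. If all cells of a finite subcomplex $X\subset\mathcal B$ have $n_j<N_j(x)$, then $x$ vanishes on $X$.*

*Proof.* Write $N_j(x)=p^r$, so that $i_1,\dots,i_r<j$. Apply Proposition 3.3 to these $r$ operations, to $K=I^n$, and to the family $z\mapsto z\times I^k$. Choose every $U_l$ inside the span of the first $j$ coordinates, and pass to inner cubes only at the end.

Every run cuts $I^n$ into $p^r$ cylinders $K'\times I^{n-j}$. The support of $z\times I^k$ misses the interior of one of them. Thus $\Lambda=0$. ∎

## 5 Dyadic Slicing

The goal of this section is the following construction.

**Proposition 5.1.** *There is a continuous map $\Phi:\mathcal B\to\mathcal Z$ of class $\iota$ such that*
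$$\mathbf M(\Phi(z))\lesssim\prod_{j=1}^cn_j^{e_j}\qquad\text{whenever }z\text{ has type }(n_1,\dots,n_c).$$

### 5.1 The slicing map

A *dyadic cube* is a face of a cube in a dyadic subdivision of $I^n$, oriented by the order of the coordinates. The *children* of a dyadic $d$-cube are the $2^d$ cubes obtained by bisecting its edges.

For $d\ge1$, each dyadic $d$-cube lies in a unique maximal one. On each maximal $d$-cube, define $h$ with values in $[0,1)$ by rescaling to unit size and interleaving the binary digits of the coordinates. Up to null sets, its subcubes of depth $m$ are the preimages of the intervals $[r2^{-dm},(r+1)2^{-dm})$. The level sets of $h$ are null.

We work with real chains $A=\sum a_\Delta\Delta$ for which $\sum|a_\Delta|\ell(\Delta)^{1/2}$ is finite. For $s\in\{\frac12,1\}$, let $\|A\|_s$ be the infimum of $\sum|a_\Delta|\ell(\Delta)^s$ over such expansions. Then $\mathbf M\le\|\cdot\|_1$ in positive dimensions, and $\partial$ is bounded in both norms.

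Let $R_t$ denote restriction to $\{h<t\}$, and put $R_J=R_{t'}-R_t$ for $J=[t,t']$. Given $\Delta$ and $t$, set $\Delta^{(0)}=\Delta$. For $m\geq 1$, let $\Delta^{(m)}$ be the depth $m$ subcube of $\Delta$ whose interval contains $t$, if there is one. Then
$$R_t\Delta\text{ is a sum of some of the children of }\Delta^{(0)},\Delta^{(1)},\dots\tag{3}$$
So $R_t$ is bounded in both norms.

Similarly, $R_J\Delta$ consists of boundedly many cubes of each size, all of side at most $\min(\ell(\Delta),|J|^{1/n})$. Consequently
$$\|R_JA\|_1\lesssim|J|^{1/(2n)}\|A\|_{1/2}.\tag{4}$$

Define relative integral cycles of dimension $n-j$ by
$$\Theta_0=[I^n],\qquad\Theta_j(t_1,\dots,t_j)=\partial R_{t_j}\Theta_{j-1}(t_1,\dots,t_{j-1}).$$
By (4) they are continuous in mass. They vanish when some $t_l$ is $0$ or $1$. Hence $\Theta_c$ extends linearly to a continuous map $\Theta:\mathcal B\to\mathcal Z$, where we reduce mod $p$ if $G=\mathbb Z_p$.

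**Lemma 5.2.** *The class of $\Theta$ is $\pm\iota$.*

*Proof.* It suffices to evaluate on $I^c/\partial I^c$. Put $S_t=\partial R_t-R_t\partial$. Then $S_0=S_1=0$, and
$$\partial S_t=-S_t\partial,\qquad\partial R_{[t,t']}=R_{[t,t']}\partial+S_{t'}-S_t.$$

Take a fine grid on $I^c$. For a cell $\sigma=\sigma_1\times\dots\times\sigma_c$, set
$$\Gamma(\sigma)=(-1)^{\sum(c-j)}A_c\cdots A_1[I^n],$$
where the sum is over those $j$ for which $\sigma_j$ is an interval. Here $A_j=R_J$ if $\sigma_j$ is the interval $J$, and $A_j=S_t$ if $\sigma_j$ is the point $t$.

The two identities show that $\Gamma$ is a chain map for the product orientations, with the factors taken in reverse order. It equals $\Theta_c$ on vertices and vanishes on $\partial I^c$. By (4), its masses on cells of positive dimension tend to zero with the mesh. Its sum over the top cells is $\pm R_{[0,1]}\cdots R_{[0,1]}[I^n]=\pm[I^n]$. ∎

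### 5.2 Counting cubes

A *flag* for $t\in I^c$ is a sequence $\Delta_0=I^n,\Delta_1,\dots,\Delta_c$ of the following kind. For some $m_j\ge0$, the cube $\Delta_j$ is a facet of a child of $\Delta_{j-1}^{(m_j)}$, the latter being formed with respect to $t_j$. By (3), $\Theta_j(t_1,\dots,t_j)$ is a combination of the cubes $\Delta_j$ in flags for $t$.

**Lemma 5.3.** *Let $z\ne0$ have type $(n_1,\dots,n_c)$. Summing over the distinct flags for points of $\operatorname{spt}z$, we have*
$$\sum\ell(\Delta_c)^k\lesssim\prod_{j=1}^cn_j^{e_j}.$$

*Proof.* Fix $m_1,\dots,m_c$, and put $\mu_l=(n-l+1)m_l$ and $n_0=1$. Then $\ell(\Delta_c)^k\le2^{-\sum\theta_l\mu_l}$.

The initial segment $\Delta_0,\dots,\Delta_j$ is determined up to boundedly many choices by $(t_1,\dots,t_j)$. Each later $\Delta_l$ can be chosen in $\lesssim2^{\mu_l}$ ways. So for every $0\le j\le c$, the number of flags is $\lesssim2^{b_j}$, where
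$$b_j=\log_2n_j+\mu_{j+1}+\dots+\mu_c.$$

Since $e_0+\dots+e_{l-1}=\theta_l$, we have
$$\sum_{j=0}^ce_jb_j=\log_2\prod_jn_j^{e_j}+\sum_l\theta_l\mu_l.$$
The contribution of these flags is therefore
$$\lesssim2^{-(\sum_je_jb_j-\min_jb_j)}\prod_jn_j^{e_j}.$$
Finally,
$$\sum_je_jb_j-\min_jb_j\ge(\min_je_j)\max_l|b_{l-1}-b_l|,\qquad b_{l-1}-b_l=\mu_l-\log_2(n_l/n_{l-1}).$$
Thus the sum over all $(m_1,\dots,m_c)$ converges, uniformly in the $n_j$. ∎

For $G=\mathbb Z_p$ multiplicities are bounded, so $\Phi=\pm\Theta$ proves Proposition 5.1.

### 5.3 Rounding integral cycles

Regard $(k+1)$-chains as functions on the union of the dyadic $(k+1)$-cubes, and define
$$\rho(v)=\lceil v-h\rceil.$$
This is integer-valued. If $A$ is integer-valued, then $\rho(A)=A$ and $\rho(v+A)=\rho(v)+A$. The following estimate is proved in Appendix A.

**Lemma A.1.** *Let $v$ be a real combination of a set $\mathcal C$ of dyadic $(k+1)$-cubes with $\sum_{\mathcal C}\ell(\Delta)^k<\infty$. Then*
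$$\mathbf M\big(\partial(\rho(v)-v)\big)\lesssim\sum_{\Delta\in\mathcal C}\ell(\Delta)^k.$$

*Proof of Proposition 5.1 when $G=\mathbb Z$.* Write $z=\sum_bg_b\delta_{(t_b,s_b)}$, with $t_b\in I^{c-1}$ and $s_b\in I$. Set
$$A=\sum_bg_bR_{s_b}\Theta_{c-1}(t_b),\qquad V=\sum_bg_bs_b\Theta_{c-1}(t_b),$$
$$\Phi_\lambda(z)=\partial\rho\big((1-\lambda)A+\lambda V\big),\qquad0\le\lambda\le1.$$

Merging equal points changes neither $A$ nor $V$. Deleting a boundary point changes neither of them, unless $s_b=1$, in which case both change by the same integral cycle. So $\Phi_\lambda(z)$ is well defined. It has finite mass by (3) and Lemma A.1.

We check continuity in $(\lambda,z)$. On a closed cell of $\mathcal B$ we may keep the $g_b$ fixed and let $(t_b,s_b)$ vary continuously. Then $v=(1-\lambda)A+\lambda V$ varies continuously in $L^1$, and so does the integer-valued function
$$H=\sum_b|g_b|\,|\Theta_{c-1}(t_b)|.$$
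We have $|v|\le H$, and hence $|\rho(v)|\le H$. Also $v-h\notin\mathbb Z$ almost everywhere, because $v$ takes countably many values outside a null set. Generalized dominated convergence, applied along almost everywhere convergent subsequences, shows that $\rho(v)$ varies continuously in $L^1$. Its boundary is therefore continuous in the flat metric.

Thus $\Phi_1$ is homotopic to $\Phi_0=\Theta$. Since $V$ is a real cycle, $\Phi_1(z)=\partial(\rho(V)-V)$. Moreover $V$ is a combination of cubes $\Delta_{c-1}$ from flags for $\operatorname{spt}z$. Each such cube belongs to a flag with $m_c=0$, for which $\ell(\Delta_c)=\ell(\Delta_{c-1})/2$. Lemmas A.1 and 5.3 give the mass bound for $\Phi=\pm\Phi_1$. ∎

## 6 Upper Bounds

### 6.1 Cartan's cycles

We recall Cartan's basis of $H_*(\mathcal B)$ [Ca, Exposés 7–10], indexed by our generators. Each generator $x$ has an associated cycle $y(x)$ of the same degree in the iterated bar construction.

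For $c=1$, let $\tau=g-1$ in the group ring, where $g$ generates $G$. Put $y(a)=[\tau]$. When $\beta a$ is a generator, put $y(\beta a)=[\tau^{p-1}|\tau]$.

For $c\ge2$, lowering all indices of $x$ by one gives a word $\beta^\varepsilon P_0^qx'$. Here $x'$ is a generator for $K(G,c-1)$, and $\varepsilon=0$ if $q=0$. Put
$$y(x)=\begin{cases}[\gamma_{p^q}y(x')]&\varepsilon=0,\\ [u^{p-1}|u],\quad u=\gamma_{p^{q-1}}y(x')&\varepsilon=1.\end{cases}$$
The divided power $\gamma_N$ repeats the contents of the outer bracket $N$ times. It is used only when $x^N\ne0$.

**Cartan's theorem.** *For each nonzero monomial $M=\prod x^{M_x}$ put $y^M=\prod\gamma_{M_x}y(x)$. These cycles form a basis of $H_*(\mathcal B)$. In this Hopf algebra, for each $y=y(x)$,*
$$\gamma_iy\cdot\gamma_jy=\binom{i+j}i\gamma_{i+j}y,\qquad\Delta\gamma_Ny=\sum_{i+j=N}\gamma_iy\otimes\gamma_jy.$$

Types add under the shuffle product, and each bracket above adds a level with one or two vertices. In the recursion we have $N_1(x)=1$ and $N_j(x)=p^qN_{j-1}(x')$. By induction, every cell in $\gamma_Ny(x)$ satisfies
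$$n_j\le N\cdot N_j(x)\quad(p=2),\qquad n_j\le2N\cdot N_j(x)\quad(p\text{ odd}).\tag{5}$$

**Lemma 6.1.** *Let $M,M'$ be monomials of the same degree. If $\langle M',y^M\rangle\ne0$, then $w(M')<w(M)$ or $M'=M$. Moreover $\langle M,y^M\rangle\ne0$.*

*Proof.* Write $M'=x_1\cdots x_r$. By the coproduct formula, there is a factorization $M=M_1\cdots M_r$ with $\langle x_b,y^{M_b}\rangle\ne0$ for every $b$.

Steenrod operations are additive, so $x_b$ is primitive and annihilates decomposable homology classes. It follows that $M_b=x^{p^q}$ for some generator $x$ and some $q\ge0$. Lemma 4.4 and (5) give $N_j(x_b)<p^{q+1}N_j(x)$. Since level numbers are powers of $p$,
$$N_j(x_b)\le p^qN_j(x)\qquad(1\le j\le c).$$

By (1), $w(x_b)\le w(M_b)$. Equality requires equality of all these level numbers. Generators have $N_1=1$, so equality forces $q=0$. Since the degrees agree, it then forces $x_b=x$. Summing the $(n/c)$-th powers of the weights proves the first assertion.

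In each degree, the pairing between the two bases is therefore a triangular matrix. It is invertible, so its diagonal entries are nonzero. ∎

### 6.2 Proofs of the main theorems

*Proof of Theorem 1.2.* The lower bound is Corollary 4.3. Let $M=\prod x^{M_x}$ be the chosen monomial of least weight in $\xi$. By Lemma 6.1, $\langle\xi,y^M\rangle\ne0$.

For each generator $x$ in $M$, let $X_x\subset\mathcal B$ be the closure of the cells in $\gamma_{M_x}y(x)$. On $X=\prod X_x$ define
$$F\big((z_x)_x\big)=\sum_x\Phi(z_x).$$
By additivity, $[F]$ is the pullback of $\iota$ under the addition map $X\to\mathcal B$. The homology image of that map contains $y^M$. Hence $F^*\xi\ne0$.

Proposition 5.1, (1) and (5), followed by Hölder's inequality, give
$$\sup\mathbf M(F)\lesssim\sum_xM_x^{c/n}w(x)\le s^{k/n}\Big(\sum_xM_xw(x)^{n/c}\Big)^{c/n}=s^{k/n}w(\xi).$$

Every generator in $M$ has weight at most $w(\xi)$, so its length is $\lesssim1+\log w(\xi)$. A generator is determined by $\varepsilon_1$ and the multiplicities of the indices $1,\dots,c-1$, since the remaining Bocksteins are forced by parity. This gives the bound on $s$. ∎

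*Proof of Theorem 1.1.* The class $\phi(a)$ is a linear combination of towers. Each tower is a power of one generator, so Theorem 1.2 applies with $s=1$. ∎

## 7 Complex Algebraic Cycles

A *tree grid with branching $B$* in $\mathbb C^m$ is a set of $B^m$ points of the following form. There are $B$ values of the first coordinate, then $B$ values of the second coordinate for each of these, and so on. The next estimate is a version of the Schwartz–Zippel lemma.

**Lemma 7.1.** *A variety of pure dimension $r$ and degree $d$ contains at most $dB^r$ points of such a grid.*

*Proof.* Induct on $m$, the case $m=0$ being trivial. We may assume that the variety is irreducible. If its first coordinate is constant, apply the induction hypothesis in that hyperplane. Otherwise each of the $B$ relevant hyperplane sections is empty, or has pure dimension $r-1$ and degree at most $d$. Apply the induction hypothesis to each of them. ∎

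*Proof of Theorem 1.3.* The estimate for $\mathbb V$ is Theorem 1.1. Suppose that $F$ detects $x_q$ and consists of complex algebraic cycles of degree at most $d$. Put $m=n/2$, $b=\lfloor q/m\rfloor$ and $B=p^b$.

Apply Proposition 3.3 to the outermost $mb$ copies of $P_1$, starting from $I^n$. Each requires a real 2-plane. Use the first complex coordinate line for $b$ rounds, then the second for $b$ rounds, and so on. Pass to inner cubes only at the end, and shrink them by a factor $\delta$.

The final pieces of any run are products of planar convex bodies. Their centroids form a tree grid with branching $B$, which does not depend on $\delta$. Since $F^*x_q\ne0$, for every $\delta>0$ there is a run in which the support of one member of $F$ meets every terminal cube.

Let $\delta\to0$. The space of runs is compact, and so is the Chow variety of effective cycles of degree at most $d$ in $\mathbb{CP}^m$. Along a subsequence we obtain a variety of pure complex dimension $k/2$ and degree at most $d$ that contains the entire grid of a limiting run. Lemma 7.1 gives
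$$d\ge B^{m-k/2}=B^{c/2}\gtrsim p^{qc/n}.\qquad∎$$

## Appendix A: Rounding Dyadic Chains

*Proof of Lemma A.1.* Write $v=\sum_{\mathcal C}a_\Delta1_\Delta$, and suppose first that $\mathcal C$ is finite. Let $t(\Delta)\in[0,1)$ be the fractional part of $\sum_{\Delta'\supseteq\Delta}a_{\Delta'}$, and put
$$\varphi_\Delta=1_{\{h<t(\Delta)\}}-t(\Delta).$$
At almost every point covered by $\mathcal C$, we have $\rho(v)-v=\varphi_\Delta$, where $\Delta$ is the smallest cube of $\mathcal C$ containing that point. Elsewhere $\rho(v)=v=0$.

Let $\Delta^+$ be the smallest cube of $\mathcal C$ strictly containing $\Delta$, and take $\varphi_{\Delta^+}=0$ if there is none. Telescoping gives
$$\rho(v)-v=\sum_{\Delta\in\mathcal C}(\varphi_\Delta-\varphi_{\Delta^+})1_\Delta.$$
Each summand is a combination, with coefficients of absolute value at most $1$, of $\Delta$ and at most two chains of the form $R_t\Delta$. By (3), its boundary has mass $\lesssim\ell(\Delta)^k$. This proves the finite case.

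In general, let $v_j$ retain only the cubes of side at least $2^{-j}$. The cubes in $\mathcal C$ have finite total measure, so almost every point belongs to only finitely many of them. The functions $\rho(v_j)-v_j$ are bounded by $1$, are supported in a fixed set of finite measure, and converge almost everywhere to $\rho(v)-v$. They therefore converge in mass. The estimate follows from lower semicontinuity of mass, applied to their boundaries. ∎
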